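\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{amsmath,amsfonts,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem*{lemma*}{Lemma}
\newtheorem*{claim*}{Claim}

\newcommand{\B}{\{0,1\}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\norm}[1]{\Vert #1 \Vert}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Par}{\mathrm{Parity}}
\newcommand{\supp}{\mathrm{supp}}

\title{Top-Down Lower Bounds with the Sharp Constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the smallest depth-$d$ De Morgan circuit for Parity has size $2^{(1+o(1))n^{1/(d-1)}}$, and that the smallest depth-$d$ formula has size $2^{(1+o(1))(d-1)n^{1/(d-1)}}$. This holds for every fixed $d\geq 2$, and uniformly for $d\leq \log n/(11\log\log n)$. Korten \cite{Kor26} recently gave a top-down proof of the lower bound $2^{\epsilon_d n^{1/(d-1)}}$, and the switching lemma gives the same bound with a small absolute constant. To our knowledge the correct constant was not known, by any method, at any depth $d\geq 4$. Our proof is also top-down. The adversary frees coordinates at random times and tracks how long it takes for one player's input to become consistent with the other player's set. The key lemma says that a round of communication multiplies this waiting time by essentially the number of bits of entropy deficit that the round uses up.
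\end{abstract}

\begin{quote}
\small
\textbf{AI Usage:} This paper, including its proofs, was produced by an AI system (Claude). It has not been refereed.
\end{quote}

\section{Introduction}

H{\aa}stad \cite{Has86} proved that depth-$d$ circuits for the parity of $n$ bits have size $2^{\Omega(n^{1/(d-1)})}$, with a constant of roughly $1/10$ in the exponent. The textbook construction has size about $2^{n^{1/(d-1)}}$. The lower bound is usually called tight, but it determines the size only up to a polynomial.

At depth 3 the gap has been closed. Paturi, Pudl\'ak and Zane \cite{PPZ99} showed that the circuit size is $\Theta(n^{1/4}2^{\sqrt n})$, and Hirahara \cite{Hir17} showed that the formula size is $2^{(2+o(1))\sqrt n}$. At larger depths, the sharp exponent has been available only under a symmetry assumption. Rossman \cite{Ros19} proved the lower bound $2^{(d-1)(n^{1/(d-1)}-1)}$ for formulas which are syntactically invariant under negating any even number of variables. For general formulas his bound \cite{Ros18} loses a constant factor in the exponent.

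The depth-3 bound of \cite{PPZ99} belongs to a line of ``top-down'' arguments, which start at the output gate and walk towards the inputs \cite{HJP95,MW19}. This line reached depth 4 in \cite{GRSS24}. Karde\c{s} and Rossman \cite{KR26} gave a top-down form of the polynomial method. Korten \cite{Kor26} then found an explicit adversary for every depth, and proved the lower bound $2^{\epsilon_d n^{1/(d-1)}}$ for some $\epsilon_d>0$. We show that $\epsilon_d$ can be replaced by $1-o(1)$. So the top-down method goes beyond the known bottom-up bounds for Parity, and shows that the textbook construction has the optimal exponent at every constant depth.

\begin{theorem}\label{thm:main}
Let $n,d\geq 2$ and $m=n^{1/(d-1)}$. Let $S_d(n)$ be the least number of gates in a depth-$d$ circuit for $\Par_n$, let $L_d(n)$ be the least number of leaves in a depth-$d$ formula for it, and let $c_d(n)$ be the least cost of a $d$-round protocol for $\mathrm{KW}(\Par_n)$. Then each of
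\[
\log_2 S_d(n),\qquad \frac{\log_2 L_d(n)}{d-1},\qquad c_d(n)
\]
equals $\bigl(1\pm O(d\,m^{-1/10})\bigr)\,m$, where the implied constant is absolute.
\end{theorem}

The relative error is $o(1)$ throughout the range $d\leq \log n/(11\log\log n)$. The result is new for $d\geq4$; at depth 3 the bounds quoted above are more precise. The proof uses only the sensitivity of Parity, and it also gives the optimal constant in the average sensitivity bound of Boppana \cite{Bop97} and Rossman \cite{Ros18} for balanced formulas.

Functions harder than Parity have recently been found. OpenAI \cite{OAI26} gave an explicit function of depth-3 complexity $2^{\omega(\sqrt n)}$. After an improvement by Chukhin (described in \cite{LZ26}), Li and Zhong \cite{LZ26} reached $2^{\Omega_d((n\log n)^{1/(d-1)})}$ for every fixed $d\geq 3$. Those results concern other functions and say nothing about Parity. We do not improve them.

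\subsection{KW Games and Formulas}
Circuits and formulas consist of unbounded fan-in AND and OR gates over literals, and ``depth $d$'' means depth at most $d$. In the game $\mathrm{KW}(f)$, one player holds a 1-input of $f$, the other holds a 0-input, and they must agree on a coordinate where the two differ. The cost of a protocol is the length of its longest message. A $d$-round protocol of cost $c$ exists exactly when $f$ has a depth-$d$ formula of fan-in at most $2^c$ \cite{KW90}.

We describe the adversary directly on a formula whose layers alternate between OR and AND. For a gate $v$, let $X_v$ be the set of inputs on which $v$ outputs 1 if $v$ is an OR, and 0 if $v$ is an AND. Let $Y_v$ be the complement of $X_v$. At $v$, the player who holds an input in $X_v$ speaks, and names a child. If the children $u$ of $v$ are gates, then
\begin{equation}\label{eq:kw}
X_v=\bigcup_u Y_u\qquad\text{and}\qquad Y_v\subseteq X_u\ \text{ for every }u.
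\end{equation}
If the children of $v$ are literals, then $Y_v$ is a subcube (or is empty).

\subsection{Where Are the Constants Lost?}
Korten's adversary keeps two dense sets $X,Y$ such that each $x\in X$ can, with probability $3/4$, be moved into $Y$ by changing a $p$-random set of coordinates. His mirror set lemma exchanges the roles of $X$ and $Y$, and multiplies $p$ by $O(k)$, where $k$ bounds the entropy deficit. Constant factors are lost in three places.

First, a fixed rate $p$ and a fixed success probability are too coarse. We free the coordinates at random times, stop when $x$ can be moved into $Y$, and record the \emph{expected waiting time}. For Parity this is $1/n$ at the start. If the first player announces the parities of $k$ equal blocks, then a neighboring input has one wrong block, and its waiting time is $k/n$. We show that this example is essentially the worst case.

Second, in \cite{Kor26} the whole deficit is charged in every round, and the deficit grows from round to round. We charge each bit only once. A round pays for the part of the deficit that disappears as coordinates are freed between the old time scale and the new one. Only the remainder is passed to the other player.

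Third, the light patterns lemma of \cite{Kor26} has a large constant and applies to a set sampled at a fixed rate. We need leading constant 1, and we need the lemma to hold at a stopping time.

\subsection{Notation}
Logarithms are base 2. For $x\in\B^n$ and $Q\subseteq[n]$, $[x]_Q$ is the subcube of strings which agree with $x$ outside $Q$. The sensitivity $s(F,x)$ is the number of coordinates whose flip at $x$ changes the value of $F$. Norms are taken under the uniform distribution. All constants hidden in $O(\cdot)$ are absolute.

A \emph{density} is a function $\mu:\B^n\to\mathbb{R}_{\geq0}$ of mean 1. We identify it with the distribution $2^{-n}\mu$, and write $\mu[A]$ for the probability of a set $A$. Its \emph{deficit} is $D(\mu)=\E_{x\sim\mu}\log\mu(x)\geq 0$, which is $n$ minus its Shannon entropy. We write $\mu^Q(x)$ for the mean of $\mu$ over $[x]_Q$. For $f:\B^I\to\mathbb{R}$ and $R\subseteq I$, we write $f_R(z)=\E[f(x)\mid x_R=z]$ with $x$ uniform.

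Each coordinate has an independent rate-one Poisson clock. Let $P(s,t]$ be the set of coordinates whose clock rings during $(s,t]$, and let $P_t=P(0,t]$. The law of $P_t$ is denoted $\cP_t$; it includes each coordinate independently with probability $1-e^{-t}$. We use two measures of the deficit which is still \emph{visible at time $t$}:
\[
D_t(\mu)=\E_{x\sim\mu}\,\E_{Q\sim\cP_t}\log\mu^Q(x),\qquad\qquad
V_t(\mu)=\max_{x\in\supp\,\mu}\E_{Q\sim\cP_t}\log\mu^Q(x).
\]
We have $D_t(\mu)=\E_Q D(\mu^Q)$, which is nonincreasing in $t$ by convexity. Also $0\leq D_t(\mu)\leq V_t(\mu)\leq\log\max\mu$. Conditioning $\mu$ on a set $A$ increases $V_t(\mu)$ by at most $\log(1/\mu[A])$.

\subsection{Roadmap and Sources}
Section~\ref{sec:lb} presents the adversary and reduces its correctness to two lemmas about random projections. These are proved in Sections~\ref{sec:light} and~\ref{sec:heavy}. Section~\ref{sec:cons} gives two further consequences. Apart from standard facts of probability, the only outside result needed for the formula lower bound is the hypercontractive inequality.

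The outline of the argument is Korten's \cite{Kor26}. From that paper we take mirror sets, guided steps, and the reduction to light patterns. Lemma~\ref{lem:power} extends his inequality for the harmonic mean transform and follows the same induction, and Section~\ref{sec:heavy} adapts the Fourier calculation in his uniformity lemma. Revealing coordinates in a random order and integrating over time comes from \cite{PPZ99,PPSZ05}. Our telescoping of entropy over the erasure rate is in the spirit of the area theorem of coding theory \cite{AKtB04}. The new ingredients are the waiting time invariant, the accounting of visible deficit, and the sharp bounds at stopping times.

\section{The Sharp Lower Bound}\label{sec:lb}

We prove the following tail bound on sensitivity.

\begin{theorem}\label{thm:sens}
There is an absolute constant $C$ such that the following holds. Let $d\geq2$, $N\geq1$ and $K=(d-1)N^{1/(d-1)}$. If $F$ is a depth-$d$ formula with $L$ leaves whose output gate is an OR, then
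\[
\Pr_{x\sim\B^n}\bigl[F(x)=1\text{ and }s(F,x)\geq N\bigr]\ \leq\ L\cdot 2^{-(1-CdK^{-1/10})K}.
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} from Theorem~\ref{thm:sens}]
After negating if necessary, a formula for Parity has an OR at the top and computes Parity or its complement. With $N=n$ the probability above is $1/2$, and $K=(d-1)m\geq m$. Hence
\[
\log L_d(n)\geq(1-Cd\,m^{-1/10})(d-1)m-1.
\]
A circuit with $S$ gates unfolds into a formula with at most $2nS^{d-1}$ leaves. A protocol of cost $c$ gives a formula with at most $2n2^{c(d-1)}$ leaves, once repeated literals under a gate are removed. Since $\log(2n)/(d-1)\leq1+\log m$, all three lower bounds follow.

The upper bounds are classical. Let $M=\lceil m\rceil$, and compute Parity by an $M$-ary tree of parity gates of height $d-1$. Write each gate and its negation as DNFs or as CNFs, alternating by level, and merge adjacent layers of the same type. The result has depth $d$, at most $M^{d-1}2^{M+1}$ gates, and fan-in at most $M2^{M-1}$. It unfolds to at most $(M2^{M-1})^{d-1}$ leaves.
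\end{proof}

\subsection{The Adversary}

The adversary holds a distribution on the speaker's side, together with a rule for stepping from it to the listener's side.

\begin{definition}[Guide]
Let $\mu$ be a density and let $Y\subseteq\B^n$. A \emph{guide} specifies a family $\cH_x\subseteq2^{[n]}$ for each $x\in\supp\,\mu$, and a distribution $\gamma(x,P)$ on $[x]_P$ for each such $x$ and each $P\subseteq[n]$. Given a time limit $b$, the \emph{guided step} samples $x\sim\mu$ independently of the clocks, waits until
\[
\tau_x=\min\bigl\{b,\ \inf\{t: P_t\in\cH_x\}\bigr\},
\]
and outputs $y\sim\gamma(x,P_{\tau_x})$. It is a \emph{$(T,b,\ell)$-guide from $\mu$ to $Y$} if:
\begin{enumerate}[(G1)]
\item $\E\tau_x\leq T$ for every $x\in\supp\,\mu$.
\item $y\in Y$ whenever $\tau_x<b$.
\item $\mu\leq2^\ell$, and conditioned on any outcome of the clocks, the density of $y$ is at most $2^\ell$.
\end{enumerate}
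\end{definition}

Only $T$ has to be controlled precisely. The parameters $b$ and $\ell$ will have polynomial slack. Note that if we condition $\mu$ on a set of probability at least $2^{-a}$, a $(T,b,\ell)$-guide becomes a $(T,b,\ell+a)$-guide.

For the rest of this section we write
\[
\epsilon=K^{-1/10},
\]
and we call a guide \emph{balanced} if $\epsilon^{-1}T\leq b\leq3\epsilon^{-2}T$. For a balanced guide, Markov's inequality gives $\Pr[\tau_x=b]\leq\epsilon$.

\begin{lemma}[Sharp Mirror Set Lemma]\label{lem:mirror}
There is an absolute constant $C_0$ such that the following holds for all sufficiently large $K$ and all $n\leq2^K$. Suppose $\mu$ has a balanced $(T,b,\ell)$-guide to $Y$, where
\[
T\leq\frac1{\epsilon K},\qquad 1\leq\ell\leq\frac{K}{\epsilon^3},\qquad V_b(\mu)\leq2K.
\]
Then there are a number $k>0$ and a density $\nu'$ supported on $Y$, with a balanced $(kT,b',\ell')$-guide to $\supp\,\mu$, such that
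\[
V_{b'}(\nu')\leq V_b(\mu)-k+C_0\epsilon K\qquad\text{and}\qquad\ell'\leq(1+\epsilon)\ell+3K/\epsilon^2.
\]
\end{lemma}

In words, multiplying the waiting time by $k$ uses up $k$ bits of visible deficit. Messages are the only source of deficit, and by the end of the protocol the waiting time must have grown by a factor of about $N$. The theorem then follows from the AM--GM inequality.

\begin{proof}[Proof of Theorem~\ref{thm:sens}]
Let $\alpha$ be the probability to be bounded. We may assume that $\alpha>0$, that $\log(L/\alpha)\leq K$, and that $Cd\epsilon<1$, since otherwise there is nothing to prove. In particular $K$ is large. Deleting unused variables gives $n\leq L\leq2^K$. By merging gates and inserting gates of fan-in one, we may assume that the layers alternate and that every leaf is at depth exactly $d$. Let $L_v$ be the number of leaves below $v$.

We will find positive numbers $k_1,\ldots,k_{d-1}$ with
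\begin{equation}\label{eq:goal}
k_1\cdots k_{d-1}\geq N\qquad\text{and}\qquad k_1+\cdots+k_{d-1}\leq\log(L/\alpha)+O(d\epsilon K).
\end{equation}
By AM--GM the sum is at least $K$, so this proves the theorem when $C$ is large enough.

After $i$ rounds, for $0\leq i\leq d-2$, the adversary has a gate $v_i$ at depth $i$, a density $\mu_i$ supported on $X_{v_i}$, and a balanced $(T_i,b_i,\ell_i)$-guide from $\mu_i$ to $Y_{v_i}$. Here
\[
T_i=\frac{k_1\cdots k_i}{N},\qquad\qquad \ell_i=4(i+1)(1+\epsilon)^i\frac{K}{\epsilon^2},
\]
and the adversary maintains
\begin{equation}\label{eq:inv}
V_{b_i}(\mu_i)+\log L_{v_i}+k_1+\cdots+k_i\leq\log(L/\alpha)+C_0\,i\,\epsilon K.
\end{equation}
Since $d\epsilon<1/C$, the right side of \eqref{eq:inv} is at most $2K$, and $\ell_i+K\leq K/\epsilon^3$.

\emph{Base case.} Let $v_0$ be the output gate, and let $\mu_0$ be uniform on the 1-inputs of sensitivity at least $N$. Then $\mu_0\leq1/\alpha$, so \eqref{eq:inv} holds. Let $b_0=1/(\epsilon N)$. The guide waits until $P_t$ contains a coordinate that is sensitive at $x$, and flips the first such coordinate. If there is none by time $b_0$, it outputs $x$. Its expected waiting time is at most $1/N$. The output is within Hamming distance 1 of $x$, so its density given the clocks is at most $(n+1)/\alpha\leq2^{K+1}\leq 2^{\ell_0}$.

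\emph{Induction step.} If $T_i>1/(\epsilon K)$, set $k_{i+1}=\cdots=k_{d-1}=\epsilon K\geq1$. Then \eqref{eq:goal} follows from \eqref{eq:inv}, and we stop. So assume $T_i\leq1/(\epsilon K)$. By \eqref{eq:kw}, some child $u$ of $v_i$ satisfies $\mu_i[Y_u]\geq L_u/L_{v_i}\geq2^{-K}$. Let $\mu$ be $\mu_i$ conditioned on $Y_u$. It has a balanced $(T_i,b_i,\ell_i+K)$-guide to $X_u\supseteq Y_{v_i}$, and
\begin{equation}\label{eq:message}
V_{b_i}(\mu)+\log L_u\leq V_{b_i}(\mu_i)+\log L_{v_i}.
\end{equation}
In particular $V_{b_i}(\mu)\leq2K$. If $i<d-2$, apply Lemma~\ref{lem:mirror} and set $v_{i+1}=u$, $\mu_{i+1}=\nu'$, $k_{i+1}=k$ and $b_{i+1}=b'$. The new guide leads to $\supp\,\mu\subseteq Y_u$. We have $(1+\epsilon)(\ell_i+K)+3K/\epsilon^2\leq\ell_{i+1}$, and \eqref{eq:inv} for $i+1$ follows from \eqref{eq:message} and the lemma.

\emph{Terminal case.} If $i=d-2$, then $Y_u$ is a subcube. Let $W$ be its set of fixed coordinates, and write $T=T_i$, $b=b_i$. Fix $x\in\supp\,\mu$, and let $\xi$ be the time of the first ring in $W$. A step that leaves $Y_u$ must change a coordinate of $W$, so (G2) gives $\tau_x\geq\min\{\xi,b\}$. Therefore $e^{-|W|b}=\Pr[\xi\geq b]\leq\Pr[\tau_x=b]\leq\epsilon$, and
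\[
T\geq\E\min\{\xi,b\}=\frac{1-e^{-|W|b}}{|W|}\geq\frac{1-\epsilon}{|W|}.
\]
On the other hand, $\mu^Q$ is supported on a subcube of codimension $|W\setminus Q|$, so $V_b(\mu)\geq D_b(\mu)\geq e^{-b}|W|$. Since $b\leq3\epsilon^7$, we get $1/T\leq V_b(\mu)+O(\epsilon K)$. Set $k_{d-1}=1/T$. The product of the $k_j$ is then $N$, and \eqref{eq:goal} follows from \eqref{eq:inv} and \eqref{eq:message}.
\end{proof}

\subsection{Proof of the Sharp Mirror Set Lemma}

We need two lemmas, whose proofs are deferred. The first controls patterns that are much \emph{less} likely than under the uniform distribution. It is stated in terms of a negative power mean. For $q=1$ this is the harmonic mean transform of \cite{Kor26}.

\begin{definition}[Power Mean Transform]
For $q\geq1$, $f:\B^I\to\mathbb{R}_{\geq0}$ and $R\subseteq I$, let
\[
M_q(f,R)=\Bigl(\E_{z\sim\B^R}f_R(z)^{-q}\Bigr)^{-1/q},
\]
with the value $0$ if $f_R$ vanishes somewhere.
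\end{definition}

By Jensen's inequality, $M_q(f,R)$ is nonincreasing in $R$, and $M_q(f,\emptyset)=\E f$.

\begin{lemma}[Stopped Light Patterns]\label{lem:light}
Let $f$ be a density on $\B^I$, let $q\geq1$, and let $\kappa=2q+4$. Let $\tau$ be a stopping time for the process $(P_t)$ on $I$, with $\tau\leq b<1/(2\kappa)$. Then
\[
\Pr\bigl[M_q(f,P_\tau)<2^{-D(f)-\kappa}\bigr]\leq\frac{D(f)+\kappa}{1-2\kappa b}\,\E\tau.
\]
\end{lemma}

The coefficient of $D(f)\,\E\tau$ tends to 1 as $b\to0$. This is best possible, as a subcube shows. The second lemma says that a guided step adds little to the deficit visible at much later times.

\begin{lemma}[Transfer Lemma]\label{lem:heavy}
Let $x\sim\mu$ and $P\sim\cP_b$ be independent. Let $y$ be a random element of $[x]_P$ whose density given $P$ is always at most $2^\ell$, where $\ell\geq1$. Let $\nu$ be the density of $y$. Then for all $t\geq4b$,
\[
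\E_{y\sim\nu}\,\E_{Q\sim\cP_t}\log\bigl(1+\nu^Q(y)\bigr)\leq D_t(\mu)+1+3\ell\sqrt{b/t}.
\]
\end{lemma}

The plan is as follows. We take a guided step from $x$ to $y$, and keep the clocks running until $y$ can return to $\supp\,\mu$. The obstacle to returning at time $t$ is that the pattern written by the first step may be light. To bound the probability of this, we apply Lemma~\ref{lem:light} to the coordinates that ring in a short initial window of length $\Delta$, after averaging out those that ring between $\Delta$ and $t$. The deficit of this window is $D_{t-\Delta}(\mu)-D_t(\mu)$ on average. Integrating over $t$ makes these differences telescope.

\begin{proof}[Proof of Lemma~\ref{lem:mirror}]
Recall that $K=\epsilon^{-10}$ and that $\epsilon$ is small. Set
\begin{gather*}
q=1/\epsilon,\qquad \kappa=2q+4,\qquad h=\lceil\epsilon^{-6}\rceil,\qquad \Delta=hb,\qquad a=\Delta/T,\\
t_0=\epsilon KT,\qquad b'=3KT/\epsilon,\qquad j=\epsilon\ell+2K/\epsilon^2.
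\end{gather*}
The hypotheses give
\begin{equation}\label{eq:params}
\epsilon^{-7}\leq a\leq4\epsilon^{-8},\qquad \Delta\leq4\epsilon,\qquad 4b\leq\Delta\leq t_0,\qquad b/t_0\leq3\epsilon^7,\qquad b/b'\leq\epsilon^9.
\end{equation}
Run the guided step, obtaining $x$, $\tau=\tau_x$ and $y$. Let $\nu$ be the density of $y$. By (G3), $\nu\leq2^\ell$, and Lemma~\ref{lem:heavy} applies with $P=P_b$.

\medskip\noindent\emph{The reverse guide.} For $z\in\supp\,\nu$ let
\[
\cH'_z=\{P:\mu^P(z)\geq2^{-j}\nu^P(z)\},
\]
and let $\tau'_z$ be the corresponding waiting time with limit $b'$. If $P\in\cH'_z$ then $\mu^P(z)>0$, and we let $\gamma'(z,P)$ be $\mu$ conditioned on $[z]_P$. Otherwise $\gamma'(z,P)$ outputs $z$. This guide satisfies (G2) with target $\supp\,\mu$.

Fix the clocks. The sets $P_t$ take at most $n+1$ values. If the reverse step starts from $\nu$, then stopping at a given set $P$ with $P\in\cH'_z$ contributes at most $\mu\cdot\nu^P/\mu^P\leq2^j\mu$ to the density of the output. The remaining starting points contribute at most $\nu$. So
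\begin{equation}\label{eq:congestion}
\text{given the clocks, the reverse step from $\nu$ has output density at most }(n+2)2^{j+\ell}.
\end{equation}

To estimate the waiting time, we reuse the clocks of the forward step. Let $Q_u=P(\tau,\tau+u]$. By the strong Markov property, $(Q_u)$ is a copy of $(P_u)$ which is independent of $(x,y)$. So if $\sigma=\inf\{u:Q_u\in\cH'_y\}$, then
\begin{equation}\label{eq:integral}
\E_{z\sim\nu}\,\E\tau'_z=\int_0^{b'}\Pr[\sigma>t]\,dt.
\end{equation}

\begin{claim*}
For every $t\geq2t_0$,
\[
\Pr[\sigma>t]\leq(1+O(\epsilon))\,\frac{T}{\Delta}\bigl(D_{t-\Delta}(\mu)-D_t(\mu)\bigr)+O(\epsilon^2).
\]
\end{claim*}

\noindent\emph{Proof of the claim.} It suffices to bound the probability that $Q_{t-\tau}=P(\tau,t]$ is not in $\cH'_y$. Let
\[
U=P(\Delta,t],\qquad R=P_t\setminus P(\tau,t].
\]
Then $P_t=P_\Delta\cup U$, $R\subseteq P_\tau\subseteq P_\Delta$, and $R\cap U=\emptyset$. Define a density $f$ on $\B^{P_\Delta}$ by
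\[
f(z_{P_\Delta})=\frac{\mu^U(z)}{\mu^{P_t}(x)}\qquad\text{for }z\in[x]_{P_t}.
\]
This is well defined because $\mu^U$ ignores the coordinates in $U$. It depends only on $P_\Delta$, $U$ and the cube $[x]_{P_t}=[y]_{P_t}$. Averaging over $P_\Delta\setminus R$ gives
\begin{equation}\label{eq:factor}
\mu^{P(\tau,t]}(y)=\mu^{P_t}(x)\,f_R(y_R).
\end{equation}
The function $f$ ignores the coordinates in $U$, and on $P_\Delta\setminus U$ it is the conditional density of $x$ given the clocks and the cube. Since $U\sim\cP_{t-\Delta}$,
\begin{equation}\label{eq:chain}
\E D(f)=\E\log\frac{\mu^U(x)}{\mu^{P_t}(x)}=D_{t-\Delta}(\mu)-D_t(\mu).
\end{equation}
We consider four bad events.

\medskip\noindent\emph{Event 1: $M_q(f,R)<2^{-a}$.} This is the main term. Condition on $\cG=(x,U,P_\Delta)$, which fixes $f$. The first ring times of the coordinates in $P_\Delta$ are now independent, and each exceeds $u\in[0,\Delta)$ with probability $e^{-\phi(u)}$, where
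\[
\phi(u)=\ln\frac{1-e^{-\Delta}}{e^{-u}-e^{-\Delta}}.
\]
So after the time change $\phi$, the process $(P_u)_{u<\Delta}$ is the standard process on the coordinate set $P_\Delta$, and $\phi(\tau)$ is a stopping time for it. For $u\leq b$,
\[
\phi'(u)=1+\frac1{e^{\Delta-u}-1}\leq1+\frac1{\Delta-b}\leq\frac{1+O(\epsilon)}{\Delta}.
\]
Hence $\phi(\tau)\leq(1+O(\epsilon))\tau/\Delta$ and $\kappa\phi(b)=O(\epsilon^5)$. Since $R\subseteq P_\tau$, Lemma~\ref{lem:light} gives
\begin{equation}\label{eq:cond}
\Pr\bigl[M_q(f,R)<2^{-D(f)-\kappa}\bigm|\cG\bigr]\leq(1+O(\epsilon))\,(D(f)+\kappa)\,\frac{\E[\tau\mid\cG]}{\Delta}.
\end{equation}

We next show that the conditioning barely affects the mean of $\tau$. Fix $x$. Since $U$ is independent of the clocks up to time $\Delta$, we have $\E[\tau\mid\cG]=\E[\tau_x\mid P_\Delta]$. Split $(0,\Delta]$ into $h$ intervals of length $b$, and apply the stopping rule of $x$ to each interval separately. This gives independent copies $\tau^{(1)},\ldots,\tau^{(h)}$ of $\tau_x$. The set $P_\Delta$ is symmetric in the intervals, so
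\[
\E[\tau_x\mid P_\Delta]=\E\Bigl[\tfrac1h\textstyle\sum_i\tau^{(i)}\Bigm|P_\Delta\Bigr].
\]
This variable has mean at most $T$ and variance at most $\E\tau_x^2/h\leq bT/h$. By Chebyshev's inequality, it exceeds $(1+\epsilon)T$ with probability at most $b/(h\epsilon^2T)\leq3\epsilon^2$.

When $\E[\tau\mid\cG]\leq(1+\epsilon)T$, Event 1 has conditional probability at most $(1+O(\epsilon))(D(f)+\kappa)/a$. Indeed, this is trivial if $D(f)+\kappa\geq a$, and otherwise it follows from \eqref{eq:cond}. By \eqref{eq:chain} and $\kappa/a=O(\epsilon^6)$, the probability of Event 1 is at most the bound in the claim. It remains to show that the other events have probability $O(\epsilon^2)$.

\medskip\noindent\emph{Event 2: $M_q(f,R)\geq2^{-a}$, but $f_R(y_R)<2^{-a-\epsilon(\ell+2K)}$.} Fix the clocks. As $\tau$ varies, $R$ ranges over a chain of at most $n+1$ sets. Fix one such set $R_0$. In any cube $[z]_{P_t}$ whose function $f$ has $M_q(f,R_0)\geq2^{-a}$, Markov's inequality for $f_{R_0}^{-q}$ shows that at most a $2^{-\ell-2K}$ fraction of the points $z$ have $f_{R_0}(z_{R_0})<2^{-a-\epsilon(\ell+2K)}$. The union of these points, over all such cubes, is a set that depends only on the clocks and $R_0$. By (G3), $y$ lies in it with probability at most $2^{-2K}$. So Event 2 has probability at most $(n+1)2^{-2K}\leq2^{1-K}$.

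\medskip\noindent\emph{Event 3: $\mu^{P_t}(x)<2^{-K}$.} Since $x\sim\mu$ is independent of $P_t$, this has probability at most $2^{-K}$.

\medskip\noindent\emph{Event 4: $\nu^{Q_u}(y)>2^{K/\epsilon^2+2K}$ for some $u\geq t_0$.} By Lemma~\ref{lem:heavy} and \eqref{eq:params},
\[
\E\log\bigl(1+\nu^{Q_{t_0}}(y)\bigr)\leq2K+1+3K\epsilon^{-3}\sqrt{3\epsilon^7}\leq3K.
\]
So $\nu^{Q_{t_0}}(y)\leq2^{K/\epsilon^2}$ except with probability $3\epsilon^2$. For fixed sets $Q\subseteq Q'$ we have $\E_{y\sim\nu}[\nu^{Q'}(y)/\nu^Q(y)]\leq1$. The process $(Q_u)$ is independent of $y$ and takes at most $n+1$ values. Hence, except with probability $(n+1)2^{-2K}$, we have $\nu^{Q_u}(y)\leq2^{2K}\nu^{Q_{t_0}}(y)$ for all $u\geq t_0$.

\medskip
Suppose that none of the four events occurs. By \eqref{eq:factor},
\[
\mu^{P(\tau,t]}(y)\geq2^{-K-a-\epsilon(\ell+2K)}\geq2^{-\epsilon\ell-3K}.
\]
Since $t-\tau\geq t_0$, we also have $\nu^{P(\tau,t]}(y)\leq2^{K/\epsilon^2+2K}$. By the choice of $j$, this gives $P(\tau,t]\in\cH'_y$, and so $\sigma\leq t$. The claim is proved.

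\medskip\noindent\emph{Choosing the mirror set.} Since $D_t(\mu)$ is nonincreasing and $2t_0-\Delta\geq b$,
\[
\int_{2t_0}^{b'}\bigl(D_{t-\Delta}(\mu)-D_t(\mu)\bigr)dt=\int_{2t_0-\Delta}^{2t_0}D_t(\mu)\,dt-\int_{b'-\Delta}^{b'}D_t(\mu)\,dt\leq\Delta\bigl(D_b(\mu)-D_{b'}(\mu)\bigr).
\]
For $z\in\supp\,\nu$ define the nonnegative quantities
\[
k(z)=\frac{\E\tau'_z}{T},\qquad\qquad v(z)=\E_{Q\sim\cP_{b'}}\log\bigl(1+\nu^Q(z)\bigr).
\]
Insert the claim into \eqref{eq:integral}. Both $2t_0$ and $\epsilon^2b'$ are $O(\epsilon KT)$, and $D_b(\mu)\leq2K$. So
\[
\E_{z\sim\nu}k(z)\leq D_b(\mu)-D_{b'}(\mu)+O(\epsilon K).
\]
Lemma~\ref{lem:heavy} and \eqref{eq:params} give
\[
\E_{z\sim\nu}v(z)\leq D_{b'}(\mu)+O(\epsilon K).
\]
Adding these, $\E_{z\sim\nu}[k(z)+v(z)]\leq V_b(\mu)+O(\epsilon K)$. By Markov's inequality, with probability at least $2\epsilon$ the value $k(z)+v(z)$ is at most $(1-2\epsilon)^{-1}$ times this bound. Also $\nu[Y]\geq1-\epsilon$ by (G2). Thus, with probability at least $\epsilon$ over $z\sim\nu$,
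\[
z\in Y\qquad\text{and}\qquad k(z)+v(z)\leq V_b(\mu)+O(\epsilon K).
\]
For such $z$, round $k(z)$ up to a positive multiple of $\epsilon K$. The result lies in $[\epsilon K,3K]$, so it takes at most $3/\epsilon$ values. Choosing the most likely value $k$, we obtain a set $Y'\subseteq Y\cap\supp\,\nu$ with $\nu[Y']\geq\epsilon^2/3$ on which
\[
k(z)\leq k\qquad\text{and}\qquad v(z)\leq V_b(\mu)-k+O(\epsilon K).
\]

Let $\nu'$ be $\nu$ conditioned on $Y'$. Then $V_{b'}(\nu')\leq\max_{Y'}v+\log(3/\epsilon^2)\leq V_b(\mu)-k+O(\epsilon K)$. The reverse guide from $\nu'$ satisfies (G1) with parameter $kT$. It is balanced, because $b'/(kT)=3K/(\epsilon k)$ lies in $[\epsilon^{-1},3\epsilon^{-2}]$. By \eqref{eq:congestion} and $\nu\leq2^\ell$, it satisfies (G3) with
\[
\ell'=\ell+j+\log(n+2)+\log(3/\epsilon^2)\leq(1+\epsilon)\ell+3K/\epsilon^2.\qedhere
\]
\end{proof}

\section{Random Projections at a Stopping Time}\label{sec:light}

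In this section we prove Lemma~\ref{lem:light}. We first show that $M_q(f,P_s)$ is large with probability about $e^{-sD(f)}$ at one fixed time $s$. We then convert this exponentially small probability into a bound at all much earlier stopping times. Neither step loses a constant factor.

\subsection{The Power Mean Inequality}
The following inequality is of reverse hypercontractive type \cite{Bor82}. We use the reverse Minkowski inequality: for $p\leq1$, $p\neq0$, the map $g\mapsto\norm{g}_p=(\E g^p)^{1/p}$ is concave on nonnegative functions. In particular, $M_q(f,R)$ is concave in $f$.

\begin{lemma}\label{lem:power}
Let $q\geq1$, $\theta=1/(2q+4)$ and $s=\theta\ln2$. For every $f:\B^I\to\mathbb{R}_{\geq0}$,
\[
\Phi(f):=\Bigl(\E_{R\sim\cP_s}M_q(f,R)^\theta\Bigr)^{1/\theta}\geq\bigl(\E\sqrt f\bigr)^2.
\]
\end{lemma}

Equality holds when $f$ is the indicator of a subcube.

\begin{proof}
We use induction on $|I|$; the case $I=\emptyset$ is trivial. A coordinate lies outside $R$ with probability $2^{-\theta}$.

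Let $|I|=1$. By homogeneity we may assume that $f$ takes the values $1+u$ and $1-u$, with $u\in[0,1]$. Put $z=(1-u^2)^{1/4}$, so that $(\E\sqrt f)^2=(1+z^2)/2$. For $u<1$,
\[
\frac{(1+u)^q+(1-u)^q}{2}\leq\cosh(qu)\leq e^{q^2u^2/2}\leq(1-u^2)^{-q^2/2}=z^{-2q^2}.
\]
Dividing by $(1-u^2)^q=z^{4q}$ gives $M_q(f,I)^{-q}\leq z^{-2q^2-4q}$. That is, $M_q(f,I)^\theta\geq z$, and this also holds for $u=1$. It remains to check that
\[
2^{-\theta}+(1-2^{-\theta})z\geq\Bigl(\frac{1+z^2}{2}\Bigr)^\theta\qquad\text{for }0\leq z\leq1.
\]
The two sides agree at $z=0$ and at $z=1$, and the left side is linear. The right side is convex on $[0,1]$, because $\ln(1+z^2)$ is convex there. This proves the one-bit case.

For the inductive step fix $i\in I$, and let $f_0,f_1$ be the two restrictions of $f$ at coordinate $i$. For $S\subseteq I\setminus\{i\}$ put $m_c(S)=M_q(f_c,S)$. By concavity and by the definition of $M_q$,
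\[
M_q(f,S)\geq\frac{m_0(S)+m_1(S)}{2},\qquad
M_q(f,S\cup\{i\})=\Bigl(\frac{m_0(S)^{-q}+m_1(S)^{-q}}{2}\Bigr)^{-1/q},
\]
where the last expression is $0$ if some $m_c(S)=0$. The one-bit case, applied to $c\mapsto m_c(S)$, now gives
\[
2^{-\theta}M_q(f,S)^\theta+(1-2^{-\theta})M_q(f,S\cup\{i\})^\theta\geq\Bigl(\frac{\sqrt{m_0(S)}+\sqrt{m_1(S)}}{2}\Bigr)^{2\theta}.
\]
Average over $S\sim\cP_s$ on $I\setminus\{i\}$. Taking norms with respect to this distribution, and using $2\theta\leq1$,
\[
\sqrt{\Phi(f)}\geq\Bigl\Vert\frac{\sqrt{m_0}+\sqrt{m_1}}{2}\Bigr\Vert_{2\theta}\geq\frac{\norm{\sqrt{m_0}}_{2\theta}+\norm{\sqrt{m_1}}_{2\theta}}{2}=\frac{\sqrt{\Phi(f_0)}+\sqrt{\Phi(f_1)}}{2}.
\]
By the inductive hypothesis, the right side is at least $\E\sqrt f$.
\end{proof}

\subsection{Downward-Closed Families}
If a random set lies in a downward-closed family with probability $e^{-ks}$ at time $s$, then it does so with probability at least $e^{-ks/h}$ at time $s/h$, for every positive integer $h$. This standard fact \cite{BT87} is used in \cite{Kor26}. We need a version for stopping times.

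\begin{lemma}[Stopping Lemma]\label{lem:stop}
Let $\cA\subseteq2^I$ be downward closed, and let $0\leq b<s$ and $k\geq0$. Suppose that $\Pr[P_s\in\cA]\geq e^{-k(s-b)}$. Then every stopping time $\tau\leq b$ for $(P_t)$ satisfies
\[
\Pr[P_\tau\notin\cA]\leq k\,\E\tau.
\]
\end{lemma}

\begin{proof}
Let $p(t)=\Pr[P_t\in\cA]$. For $t\leq b$ we have $e^{kt}p(t)\leq e^{kb}\leq e^{ks}p(s)$. So the maximum of the continuous function $e^{kt}p(t)$ on $[0,s]$ is attained at some $s^*\in[b,s]$. For $t\leq s^*$ define
\[
Z_t=\frac{\Pr[P_{s^*}\in\cA\mid P_t]}{p(s^*)}.
\]
By the Markov property, this is a bounded martingale with $Z_0=1$. Since $\cA$ is downward closed, $Z_t=0$ whenever $P_t\notin\cA$. For the same reason, $P_{s^*}\in\cA$ implies $P(t,s^*]\in\cA$. So by the choice of $s^*$,
\[
Z_t\leq\frac{p(s^*-t)}{p(s^*)}\leq e^{kt}.
\]
Thus $e^{-k\tau}Z_\tau$ is at most the indicator of $P_\tau\in\cA$. Write $e^{-k\tau}=1-\int_0^bke^{-kt}\mathbf 1\{\tau>t\}\,dt$. Optional stopping gives $\E Z_\tau=1$ and $\E[Z_\tau\mathbf 1\{\tau>t\}]=\E[Z_t\mathbf 1\{\tau>t\}]$. Therefore
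\[
\Pr[P_\tau\in\cA]\geq1-\int_0^bke^{-kt}\,\E[Z_t\mathbf 1\{\tau>t\}]\,dt\geq1-k\int_0^b\Pr[\tau>t]\,dt=1-k\,\E\tau.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:light}]
Let $D=D(f)$, $\theta=1/\kappa$ and $s=\theta\ln2$. The family $\cA=\{R:M_q(f,R)\geq2^{-D-\kappa}\}$ is downward closed. By Jensen's inequality, $\E\sqrt f=\E_{x\sim f}f(x)^{-1/2}\geq2^{-D/2}$. So Lemma~\ref{lem:power} gives $\E\,M_q(f,P_s)^\theta\geq2^{-\theta D}$. The variable $M_q(f,P_s)^\theta$ is at most 1, and it is less than $2^{-\theta D-1}$ when $P_s\notin\cA$. Hence
\[
\Pr[P_s\in\cA]\geq2^{-\theta D-1}=e^{-s(D+\kappa)}.
\]
Apply Lemma~\ref{lem:stop} with $k=(D+\kappa)/(1-b/s)$, noting that $b/s\leq2\kappa b<1$.
\end{proof}

\section{A Guided Step Creates Little Visible Deficit}\label{sec:heavy}

It remains to prove Lemma~\ref{lem:heavy}. Here the concern is with patterns that are much \emph{more} likely than under the uniform distribution. We use two forms of Bonami's hypercontractive inequality \cite{Bon70} (see \cite[Chapter 9]{OD14}). As usual, $\widehat f(A)=\E_z f(z)(-1)^{\sum_{i\in A}z_i}$.

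\begin{lemma*}[Hypercontractivity]
For every $f:\B^I\to\mathbb{R}$, $q\geq2$ and $\rho\in[0,1]$,
\[
\norm{f}_q^2\leq\sum_{A\subseteq I}(q-1)^{|A|}\widehat f(A)^2\qquad\text{and}\qquad\sum_{A\subseteq I}\rho^{|A|}\widehat f(A)^2\leq\norm{f}_{1+\rho}^2.
\]
\end{lemma*}

\begin{proof}[Proof of Lemma~\ref{lem:heavy}]
Let $w=1+\nu$, so that $1\leq w\leq2^{\ell+1}$ and $\E w=2$. Sample $Q\sim\cP_t$ independently of $(x,P,y)$. Put $S=P\cup Q$, $R=P\setminus Q$ and $q=\sqrt{t/b}\geq2$. Let $f$ be the restriction of $w/w^S$ to the cube $[x]_S=[y]_S$. It is a density on $\B^S$ which is bounded by $2^{\ell+1}$. We must bound the expectation of
\begin{equation}\label{eq:three}
\log w^Q(y)=\log w^S(x)+\log\frac{f_R(y_R)}{\norm{f_R}_q}+\log\norm{f_R}_q.
\end{equation}

For the first term, $S\sim\cP_{t+b}$ is independent of $x$. For fixed $S$, Jensen's inequality gives $\E_{x\sim\mu}\log(w^S(x)/\mu^S(x))\leq\log\E w^S=1$. So the first term has mean at most $D_{t+b}(\mu)+1\leq D_t(\mu)+1$.

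For the second term, fix $P$ and $Q$. Let $\psi(z)=(f_R(z_R)/\norm{f_R}_q)^q$, where $f$ is the function attached to the cube $[z]_S$. Then $\psi$ has mean 1 on every such cube. The density of $y$ is at most $2^\ell$, so $\E\psi(y)\leq2^\ell$. By Jensen's inequality, the second term has mean at most $\ell/q$.

For the third term, fix $x$ and $S$, which fixes $f$. Then $R$ includes each element of $S$ independently with probability
\[
r=\frac{(1-e^{-b})e^{-t}}{1-e^{-b-t}}\leq\frac{b}{e^t-1}\leq\frac bt=\frac1{q^2}.
\]
Let $\rho=r(q-1)\leq1/q$. The Fourier coefficients of $f_R$ are the numbers $\widehat f(A)$ with $A\subseteq R$. Applying the two forms of hypercontractivity in turn,
\[
\E_R\norm{f_R}_q^2\leq\sum_{A\subseteq S}r^{|A|}(q-1)^{|A|}\widehat f(A)^2\leq\norm{f}_{1+\rho}^2\leq2^{2\rho(\ell+1)},
\]
where the last step uses $\E f^{1+\rho}\leq(\max f)^\rho$. So the third term has mean at most $\rho(\ell+1)\leq2\ell/q$. Summing the three bounds in \eqref{eq:three} proves the lemma.
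\end{proof}

\section{Two Further Consequences}\label{sec:cons}

In this section $d\geq2$ is fixed. The first corollary gives the optimal constant in the bound of \cite{Bop97,Ros18} for balanced functions. Parity shows that it cannot be improved.

\begin{corollary}
Let $F$ be a depth-$d$ formula with at most $L$ leaves and $\Pr_x[F(x)=1]=1/2$. Then, as $L\to\infty$,
\[
\E_x\,s(F,x)\leq(1+o(1))\Bigl(\frac{\log L}{d-1}\Bigr)^{d-1}.
\]
\end{corollary}

\begin{proof}
We may assume that the output gate is an OR. Fix $\delta\in(0,1/4]$, and let $N_0=((1+4\delta)\log L/(d-1))^{d-1}$. For $N\geq N_0$ and $K=(d-1)N^{1/(d-1)}$ we have $\log L\leq(1-2\delta)K$. So for large $L$, Theorem~\ref{thm:sens} gives $\Pr[F(x)=1,\ s(F,x)\geq N]\leq2^{-\delta K}$. The sum of these bounds over the integers $N\geq N_0$ is $o(1)$. Each sensitive edge has exactly one endpoint in $F^{-1}(1)$, so
\[
\E_x s(F,x)=2\,\E_x[F(x)s(F,x)]\leq N_0+o(1).
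\]
Since $\delta$ was arbitrary, the corollary follows.
\end{proof}

\begin{corollary}
Fix $\gamma\in(0,1]$. A depth-$d$ formula which agrees with $\Par_n$ on at least a $(1+\gamma)/2$ fraction of the inputs has at least $2^{(1-o(1))(d-1)(\gamma n)^{1/(d-1)}}$ leaves. A depth-$d$ circuit which does so has at least $2^{(1-o(1))(\gamma n)^{1/(d-1)}}$ gates.
\end{corollary}

\begin{proof}
After negating the formula and one variable if necessary, the output gate is an OR. Let $A$ and $A'$ be the sets of odd and even inputs that the formula accepts. The agreement assumption says that $|A|-|A'|\geq\gamma2^{n-1}$. At most $n|A'|$ of the $n|A|$ edges at $A$ are insensitive, so the average sensitivity on $A$ is at least $\gamma n2^{n-1}/|A|$. Since $|A|\leq2^{n-1}$ and sensitivity is at most $n$, at least $2^{n-1}/n$ points of $A$ have sensitivity at least $\gamma n-1$. Apply Theorem~\ref{thm:sens} with $N=\gamma n-1$. The circuit bound follows by unfolding.
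\end{proof}

Besides $\gamma=1$, these exponents are also optimal at $\gamma=1/2$. Indeed, as in \cite{BT15}, the OR of the parities of the two halves of the input agrees with Parity on $3/4$ of the inputs.

\end{document}
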